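# Linear-size sparsifiers for hypergraphs and for sums of seminorms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every sum of seminorms on $\mathbb R^n$ has an $\varepsilon$-sparsifier with $O(n/\varepsilon^2)$ terms. In particular, every weighted hypergraph on $n$ vertices has a cut sparsifier with $O(n/\varepsilon^2)$ hyperedges, which is optimal. By a second argument, every weighted hypergraph has a spectral sparsifier with $O(n\varepsilon^{-2}\log^4(2/\varepsilon))$ hyperedges. The best previous bound for both hypergraph problems was $O(n\log n/\varepsilon^2)$. In contrast, sums of squares of arbitrary seminorms can require $\Omega(n\log n)$ terms.

## 1. Introduction

Let $f_1,\dots,f_m$ be nonnegative functions on a common domain. An *$\varepsilon$-sparsifier* of their sum is a vector $c\in\mathbb R^m_{\ge0}$ such that
$$(1-\varepsilon)\sum_i f_i\le\sum_i c_if_i\le(1+\varepsilon)\sum_i f_i\quad\text{everywhere.}$$
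Its *size* is the number of nonzero $c_i$. Throughout, $0<\varepsilon<1$ and $\log=\log_2$.

For a hypergraph $H=(V,E,w)$ with $n$ vertices and positive weights, put
$$\operatorname{osc}_e(x)=\max_{u,v\in e}|x(u)-x(v)|,\qquad \mathcal E_p(x)=\sum_{e\in E}w_e\operatorname{osc}_e(x)^p\qquad(x\in\mathbb R^V).$$
A sparsifier of $\mathcal E_2$ is a *spectral sparsifier*. A sparsifier of its restriction to $\{0,1\}^V$ is a *cut sparsifier*.

### Previous results

**Graphs and linear forms.** Batson, Spielman and Srivastava [BSS] proved that graphs have spectral sparsifiers of size $O(n/\varepsilon^2)$. This is optimal even for cuts when $\varepsilon>n^{-1/2}$ [ACK+]. Reis and Rothvoss [RR] recently obtained $O(n/\varepsilon^2)$ for sums $\sum_i|\langle a_i,x\rangle|$. Dai and Kosov [DK] obtained $O_p(n/\varepsilon^2)$ for $\sum_i|\langle a_i,x\rangle|^p$ with $1<p<2$.

**Hypergraphs.** Chen, Khanna and Nagda [CKN] obtained cut sparsifiers of size $O(n\log n/\varepsilon^2)$. For spectral sparsifiers, following [SY, KKTY], Lee [Lee] and Jambulapati, Liu and Sidford [JLS] obtained $O(n\log n\log R/\varepsilon^2)$, where $R=\max|e|$. Liu and Zhang [LZ] improved this to $O(n\log n/\varepsilon^2)$, and obtained $O(n^2\log n/\varepsilon^2)$ for directed hypergraphs. They state the removal of the last $\log n$ in the undirected case as an open problem.

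**Seminorms.** Jambulapati, Lee, Liu and Sidford [JLLS] obtained $n\varepsilon^{-2}\operatorname{polylog}(n/\varepsilon)$ terms for sums of seminorms and of symmetric submodular functions. Khanna, Putterman and Sudan [KPS] extended this to monotone submodular functions.

### New results

**Theorem 1.** Every finite sum of seminorms on $\mathbb R^n$ has an $\varepsilon$-sparsifier of size at most $22500\,n/\varepsilon^2$.

**Corollary 2.**

(a) Every hypergraph has a cut sparsifier of size $O(n/\varepsilon^2)$.

(b) The same bound holds for sums of symmetric, or of monotone, submodular functions on an $n$-element set that vanish at $\emptyset$.

(c) Every directed hypergraph energy $\sum_e w_e\max_{u\in \mathrm{tail}(e),\,v\in \mathrm{head}(e)}(x(u)-x(v))_+^2$ has an $\varepsilon$-sparsifier of size $O(n^2/\varepsilon^2)$.

*Proof.* (a) Each $\operatorname{osc}_e$ is a seminorm.

(b) In the symmetric case the Lovász extension is a seminorm, as observed in [JLLS]. A monotone submodular $f$ is extended by the seminorm $x\mapsto\max_y\sum_u y_u|x_u|$, where $y$ ranges over the polymatroid of $f$.

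(c) Use the ordered-pair lift of [KPS]. Each term is a seminorm evaluated at $((x(u)-x(v))_+^2)_{u,v}\in\mathbb R^{n^2}$. ∎

Define
$$\kappa_p(\varepsilon)=\begin{cases}\varepsilon^{-2},&1\le p<2,\\ \varepsilon^{-2}\log^4(2/\varepsilon),&p=2,\\ \varepsilon^{-p}\log^2(2/\varepsilon),&p>2.\end{cases}$$

**Theorem 3.** For every $1\le p<\infty$ and every weighted hypergraph on $n$ vertices, $\mathcal E_p$ has an $\varepsilon$-sparsifier of size at most $C_p\,n\,\kappa_p(\varepsilon)$. The constant depends only on $p$.

The case $p=2$ cannot follow from a general theorem about seminorms:

**Theorem 4.** For infinitely many $n$ there is a sum of squares of seminorms on $\mathbb R^n$ all of whose $\frac12$-sparsifiers have size $\Omega(n\log n)$.

Theorem 1 and Corollary 2(a) are optimal up to a constant, by the lower bound for graphs. Theorem 3 gives the optimal dependence on $n$ for spectral sparsifiers. It improves on [LZ] whenever $\log^4(2/\varepsilon)=o(\log n)$, but I do not know whether the factor $\log^4(2/\varepsilon)$ can be removed. These are existence results, and no polynomial-time construction is claimed.

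### Techniques and related ideas

A related set calculus appears in Aswani's treatment of statistics with set-valued functions [Asw]. There, inclusions between Minkowski sums and differences replace vector-space arithmetic. An unknown amount of slack is estimated by inflating a set and charging a linear penalty for the inflation.

This penalized inflation resembles our potential function for Theorem 1. Measuring a Minkowski difference by its volume is the idea of [RR], who treat segments. The greedy use of two potentials is in the spirit of [BSS]. The penalty bounds the first variations of volume, and this lets us handle arbitrary convex bodies.

Theorem 3 uses, like [Asw], Lipschitz continuity as a zeroth-order local approximation, applied here at all scales. It also uses linear programs with random objectives [ES], exponential scaling as in precision sampling [AKO], multilevel Monte Carlo [Gil], ball growing [Awe], and tree-based compression of metrics [IW]. Everything needed from these techniques is proved below.

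## 2. Iteration

As in [RR], it suffices to remove a constant fraction of the terms at a time.

**Lemma 5.** Consider a class of nonnegative functions closed under positive scaling. Let $a,b>0$ and $\gamma\in(0,1)$. Suppose every sum of $m>M$ members has an $a(M/m)^b$-sparsifier of size at most $(1-\gamma)m$. If $\sigma=a/(1-(1-\gamma)^b)<1/2$, then every sum has a $2\sigma$-sparsifier of size at most $M$.

*Proof.* Apply the hypothesis until at most $M$ terms remain. Counted backwards from the last round, the errors are at most $a,\ a(1-\gamma)^b,\ a(1-\gamma)^{2b},\dots$. The total distortion therefore lies between $1-\sigma$ and $\exp(\sigma)\le1+2\sigma$. ∎

## 3. Proof of Theorem 1

Write $|K|$ for volume, $h_L$ for the support function of $L$, and $K\ominus L=\{y:y+L\subseteq K\}$. For a convex body $K$ and a compact convex set $L\ni0$, let
$$S(K,L)=\frac{d}{dt}\Big|_{t=0^+}|K+tL|.$$
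We use the Brunn–Minkowski inequality and these standard facts about mixed volumes [Sch, §5.1]:

- $|K+tL|$ is a polynomial in $t\ge0$ with nonnegative coefficients.
- $S(K,L)$ is Minkowski additive in $L$ and continuous in $K$.
- If $K$ is a polytope with facets $F$ and outer unit normals $u_F$, then $S(K,L)=\sum_F h_L(u_F)\operatorname{vol}_{n-1}(F)$.

The second inequality below goes back to Matheron [Mat].

**Lemma 6.** $|K+L|\ge|K|+S(K,L)$ and $|K\ominus L|\ge|K|-S(K,L)$.

*Proof.* The first inequality follows from the first fact.

For the second, suppose $K$ is a polytope. Choose $z_F\in L$ with $\langle z_F,u_F\rangle=h_L(u_F)$. Given $y\in K\setminus(K\ominus L)$, let $t\in[0,1)$ be maximal with $y+tL\subseteq K$. Then $y+tL$ touches some facet $F$, so $y+tz_F\in F$. Thus $K\setminus(K\ominus L)$ is covered by the prisms $F-[0,1]z_F$, whose volumes sum to $S(K,L)$. For general $K$, approximate by polytopes from inside. ∎

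**Proposition 7.** Let $N_1,\dots,N_m$ be seminorms on $\mathbb R^n$, with $m\ge2n$ and sum $N$. There is $s\in\{-1,0,1\}^m$ with $\lceil m/2\rceil$ nonzero entries such that $|\sum_i s_iN_i|\le10\sqrt{n/m}\,N$.

*Proof.* After passing to a quotient, we may assume that $N$ is a norm. For a continuous, even, positively 1-homogeneous function $f$, let
$$W(f)=\{y:\langle x,y\rangle\le f(x)\text{ for all }x\}.$$
This set is compact, convex and symmetric. If it is nonempty, it contains $0$, and so $f\ge0$. Put $K_i=W(N_i)$ and $Z=W(N)=\sum_iK_i$. Since $h_{K_i}=N_i$,
$$W(f)+W(g)\subseteq W(f+g),\qquad W(f)\ominus K_i\subseteq W(f-N_i).\tag{1}$$

Set $\lambda=\frac12\sqrt{nm}$ and
$$\Psi(f)=\max_{t\ge0}\ \exp(-\lambda t)\,|W(tN+f)|.$$
The volume here is nondecreasing and right-continuous in $t$, positive for large $t$, and $O(1+t^n)$. So the maximum is attained and is positive.

*One step.* Let $t$ be a maximizer and $K=W(tN+f)$. By (1) and maximality, $|K+uZ|\le\exp(\lambda u)|K|$ for all $u\ge0$. Hence $S(K,Z)\le\lambda|K|$. With $a_i=S(K,K_i)/|K|\ge0$, additivity, Lemma 6 and (1) give
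$$\sum_i a_i\le\lambda,\qquad\Psi(f\pm N_i)\ge(1\pm a_i)\Psi(f).$$
Let $b_i$ be the corresponding numbers for $-f$.

Start from $f=0$ and perform $\lceil m/2\rceil$ steps. Before each step at least $m/2$ indices are unused, so some unused $i$ has $a_i+b_i\le4\lambda/m$. Replace $f$ by $f+N_i$ if $a_i\ge b_i$, and by $f-N_i$ otherwise. The product $\Psi(f)\Psi(-f)$ is multiplied by at least
$$1-\min(a_i,b_i)^2\ge1-n/m\ge4^{-n/m}.$$

*Conclusion.* We have $\Psi(0)=(n/\lambda)^n\exp(-n)|Z|$. There are at most $2m/3$ steps, and $4^{-2n/3}\ge\exp(-n)$. The final $f=\sum_i s_iN_i$ therefore satisfies
$$\Psi(f)\Psi(-f)\ge\exp(-3n)(n/\lambda)^{2n}|Z|^2.$$
Let $t_\pm$ be maximizers for $\pm f$, and put $W_\pm=W(t_\pm N\pm f)$ and $\tau=(t_++t_-)/2$. By (1), $W_++W_-\subseteq2\tau Z$. Brunn–Minkowski gives $|W_+||W_-|\le\tau^{2n}|Z|^2$, so
$$\Psi(f)\Psi(-f)\le\exp(-2\lambda\tau)\,\tau^{2n}|Z|^2.$$
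Thus $u=\lambda\tau/n$ satisfies $u-\ln u\le3/2$, which forces $u\le5/2$. It follows that $t_\pm\le2\tau\le10\sqrt{n/m}$. Both $W_\pm$ are nonempty, so $-t_+N\le f\le t_-N$. ∎

Replacing $s$ by $-s$ if necessary, at least $m/4$ of the weights $1+s_i$ vanish. Apply Lemma 5 with $M=22500n/\varepsilon^2$, $a=\varepsilon/15$, $b=1/2$ and $\gamma=1/4$. Then $\sigma\le\varepsilon/2$, and Theorem 1 follows. ∎

## 4. Theorem 3 from an entropy bound

In Sections 4–6, fix $p$ and put $\eta=1/100$. The letter $C$ denotes constants depending only on $p$.

A *profile* of $H$ is a vector $v\in[0,1]^E$ of the form
$$v_e=w_e\sum_{j\in J}\operatorname{osc}_e(x_j)^p,$$
where $J$ is any finite set and $x_j\in\mathbb R^V$.

**Proposition 8.** For every $H$ and $\alpha\in(0,1)$ there is a set $\mathcal N\subset\mathbb R^E$ with $\log|\mathcal N|\le Cn\kappa_p(\alpha)$ and the following property. For each profile $v$, some $y\in\mathcal N$ satisfies $|v_e-y_e|\le\alpha$ for all but $3\eta|E|$ hyperedges.

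*Proof of Theorem 3 from Proposition 8.* Let $m=|E|$ and $v^x=(w_e\operatorname{osc}_e(x)^p)_e$. We claim that, for a suitable $C_1=C_1(p)$, if $m\ge C_1n\kappa_p(\varepsilon)$ then some $s\in[-1,1]^E$ has at least $\eta m$ entries equal to $\pm1$ and satisfies
$$|\langle s,v^x\rangle|\le\varepsilon\|v^x\|_1\quad\text{for all }x.\tag{2}$$
By compactness, it suffices to prove this with (2) imposed only on an arbitrary finite set of vectors $x$. Suppose it fails for such a set.

For each $\sigma\in\{\pm1\}^E$, maximize $\langle\sigma,s\rangle$ over $s\in[-1,1]^E$ subject to these constraints. The optimum is at most $m$. By linear programming duality,
$$\sigma=v-v'+b,\qquad\varepsilon(\|v\|_1+\|v'\|_1)\le m,$$
where $v,v'$ are nonnegative combinations of the $v^x$. The vector $b$ is supported where the maximizer equals $\pm1$, so it has fewer than $\eta m$ nonzero entries.

By Markov's inequality there is $G\subseteq E$, with $|E\setminus G|\le2\eta m$, on which $\sigma=v-v'$ and $v_e+v_e'\le1/(\eta\varepsilon)$. The restrictions of $\eta\varepsilon v$ and $\eta\varepsilon v'$ to $G$ are profiles of $(V,G,w)$. Approximate them by $y,y'\in\mathcal N_G$, using Proposition 8 with $\alpha=\eta\varepsilon/3$. Then the signs of $y-y'$ give $\sigma$ on all but $8\eta m$ coordinates of $E$.

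Count the choices of $G$, $y$, $y'$ and the incorrect coordinates. With $h_2$ the binary entropy function,
$$2^m\le2^{(h_2(0.02)+h_2(0.08))m}\,2^{Cn\kappa_p(\varepsilon)}\le2^{0.6m+Cn\kappa_p(\varepsilon)}.$$
This is false for large $C_1$, which proves the claim.

One of $1+s$ and $1-s$ is then an $\varepsilon$-sparsifier of size at most $(1-\eta/2)m$. For $0<t\le1$ we have $\kappa_p(ta)\le t^{-(p+9)}\kappa_p(a)$. So Lemma 5 applies with $M=C_1n\kappa_p(a)$, $b=1/(p+9)$ and $\gamma=\eta/2$. Take $a$ to be a small constant multiple of $\varepsilon$. ∎

## 5. The entropy bound from a code

To prove Proposition 8, we may assume that $H$ is connected, by taking a product over components. Give each hyperedge the *length* $r_e\in2^{\mathbb Z}$ for which $1\le w_er_e^p<2^p$. A family $(x_j)_{j\in J}$ defining a profile satisfies
$$\mu_e:=r_e^{-p}\sum_j\operatorname{osc}_e(x_j)^p\le1\quad\text{for all }e.\tag{3}$$
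Let $\xi_j$ be independent standard exponential variables, and put
$$X_j=\xi_j^{-1/p}x_j,\qquad D_e=\max_j\operatorname{osc}_e(X_j).$$
Then $\Pr[D_e\le tr_e]=\exp(-\mu_et^{-p})$ for $t>0$.

**Lemma 9.** There is $E'\subseteq E$, depending only on $H$, with $|E\setminus E'|\le2\eta|E|$, such that the following holds. For each $\delta\in(0,\frac12]$ there is a deterministic decoder, depending only on $H,p,\delta$, that maps self-delimiting binary messages to vectors $\widehat D\in\mathbb R^{E'}$. For every family satisfying (3), an encoder who sees $(X_j)$ can produce a random message of expected length at most $Cn\delta^{-p}\log^2(2/\delta)$ such that
$$\Pr\big[|\widehat D_e-D_e|>54\delta r_e\big]\le\delta^2\quad\text{for each }e\in E'.$$

*Proof of Proposition 8 from Lemma 9.* Let $\psi(t)=\min(1,(t-1)_+)$. Then
$$\mathbb E\,\psi(D_e/r_e)=\varphi(\mu_e),\qquad\varphi(\mu)=\int_1^2\big(1-\exp(-\mu t^{-p})\big)\,dt.$$
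On $[0,1]$ we have $\varphi'\ge2^{-p}/3$. Since $v_e=w_er_e^p\mu_e$, an estimate of $\varphi(\mu_e)$ gives an estimate of $v_e$ with at most $C$ times the error.

Let $Y_e^k=\psi(\widehat D_e/r_e)$ at precision $\delta=2^{-k}$, and let $Y_e^0=0$. By Lemma 9,
$$\mathbb E\big(Y_e^k-\psi(D_e/r_e)\big)^2\le C4^{-k}.$$
If $Y^k$ and $Y^{k-1}$ are computed from the same $\xi$, then $Y_e^k-Y_e^{k-1}$ has second moment at most $C4^{-k}$. The two messages have expected total length at most $Cnc_k$, where $c_k=2^{pk}k^2$.

Fix $K$, and set
$$\Sigma=\sum_{k=1}^K2^{-k}\sqrt{c_k},\qquad n_k=\big\lceil4^K\Sigma\,2^{-k}/\sqrt{c_k}\big\rceil.$$
For each $k\le K$, independently, average $n_k$ independent copies of $Y^k-Y^{k-1}$. Add these averages. For $e\in E'$, the result estimates $\varphi(\mu_e)$ with mean squared error at most
$$C4^{-K}+C\sum_k4^{-k}/n_k\le C4^{-K}.$$
Since $\sum_kc_k\le4^K\Sigma^2$, the expected total message length is at most $Cn\sum_kn_kc_k\le Cn4^K\Sigma^2$.

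By Markov's inequality, in some outcome both the total length and the squared error summed over $E'$ are at most three times their expectations. Choose $2^{-K}$ comparable to a sufficiently small constant times $\alpha$. In that outcome, $v_e$ is recovered within $\alpha$ for all but $\eta|E|$ members of $E'$.

Finally, $\Sigma$ is $O(1)$ for $p<2$, $O(K^2)$ for $p=2$, and $O(K2^{(p/2-1)K})$ for $p>2$. So the length is at most $Cn\kappa_p(\alpha)$. Let $\mathcal N$ consist of the outputs on all messages of at most this length, extended by zero outside $E'$. ∎

## 6. Proof of Lemma 9

Write $x(u)=(x_j(u))_j$, $X(u)=(X_j(u))_j$ and $L=\log(2/\delta)$. The number $D_e$ is the $\ell_\infty$-diameter of $X(e)$.

We send rounded differences of $X$ along a forest. Few links have high rank, so those links can be described very precisely. Each index $j$ is identified by a prefix of a random name, with longer prefixes at higher ranks. A greedy covering ensures that even a very large hyperedge depends on few short prefixes.

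### Step 0. A moment estimate

For a deterministic $a\in\mathbb R^J$ and $\theta>0$, put
$$A(a,\theta)=\{j:|a_j|\xi_j^{-1/p}\ge\theta\},\qquad\Lambda(a,\theta)=\sum_{k\ge0}|A(a,2^k\theta)|.$$
The count $|A(a,\theta)|$ is a sum of independent indicators with mean at most $\nu=\|a\|_p^p/\theta^p$. Its fourth moment is at most $15(\nu+\nu^4)$. Summing $L^4$ norms over $k$ gives
$$\big(\mathbb E\,\Lambda(a,\theta)^4\big)^{1/4}\le C\big(1+\|a\|_p^p/\theta^p\big).\tag{4}$$
A list of integers indexed by $A(a,\theta)$, the $j$th bounded in absolute value by $|a_j|\xi_j^{-1/p}/\theta$, has a self-delimiting description of length $C(1+\Lambda(a,\theta))$.

### Step 1. Cells

Let $\rho$ be the shortest-path metric obtained by joining any two vertices of $e$ by an edge of length $r_e$. By (3),
$$\|x(u)-x(v)\|_p\le\rho(u,v).\tag{5}$$

All scales $r,s$ below are powers of two. Set $P_s=V$ for $s$ smaller than every nonzero distance. Inductively, let $P_{2s}$ be a maximal subset of $P_s$ with pairwise distances greater than $2s$, and map each point of $P_s$ to a nearest point of $P_{2s}$. Composing gives maps $V\to P_s$ that move points by at most $2s$.

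The fibres of these maps are the *$s$-cells*. They have diameter at most $4s$, and each lies in a $2s$-cell. An $s$-cell is *split* if it differs from that $2s$-cell. The split cells of all scales are distinct members of a laminar family, so there are at most $2n$ of them.

Let $F_r$ be the set of hyperedges of length $r$ that meet at least two $r$-cells. Let $U_r$ be the set of $r$-cells they meet. Then
$$\sum_r|U_r|\le8n.\tag{6}$$
Indeed, the point of $P_r$ representing a cell of $U_r$ has another point of $P_r$ within distance $5r$. Charge the cell to its own point if that point is outside $P_{16r}$, and to the neighbour otherwise. This charges only points of $P_r\setminus P_{16r}$, each at most twice. Each vertex lies in $P_r\setminus P_{16r}$ for at most four scales.

### Step 2. A forest at each scale

Fix $r$ with $F_r\ne\emptyset$, and regard $F_r$ as a multi-hypergraph on $U_r$. For $B\subseteq U_r$, define
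$$\operatorname{vol}(B)=|B|+\frac{|U_r|}{|F_r|}\,\#\{e\in F_r:e\subseteq B\}.$$
Choose a remaining cell, called a *root*. Let $B_k$ be the ball of $k$ hops about it in the hypergraph induced on the remaining cells. Take the least $k\ge0$ with $\operatorname{vol}(B_{k+1})\le(1+\eta)\operatorname{vol}(B_k)$. Remove $B_k$ as a *piece*, and discard the remaining hyperedges that cross its boundary. Repeat until no cell remains.

The volumes of the pieces sum to at most $2|U_r|$. Hyperedges discarded in a round lie in $B_{k+1}$ but not in $B_k$. So at most $2\eta|F_r|$ are discarded in total.

At every scale, each $r$-cell outside $U_r$ is a piece and a root by itself. Let $E_r'$ consist of the undiscarded hyperedges of length $r$, and put $E'=\bigcup_rE_r'$. Each member of $E_r'$ lies in one piece.

Put $\Gamma=16^p$ and fix an integer $h$ with $(1+\eta)^h\ge\Gamma$. In a piece $B_k$, give a cell at hop distance $d\ge1$ from the root the *rank* $\lfloor(k-d)/h\rfloor$. Link it to a cell $\min(h,d)$ hops closer to the root along a shortest path. Roots have rank $\infty$.

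Each link either increases rank by one or ends at the root. Points in linked cells are within distance $9hr$. By the choice of $k$, $\operatorname{vol}(B_{k-ih})\le\Gamma^{-i}\operatorname{vol}(B_k)$ whenever $ih\le k$. Hence
$$\#\{r\text{-cells of rank }i\}\le2|U_r|\Gamma^{-i}.\tag{7}$$

### Step 3. Owners and chains

Fix $r$ with $E_r'\ne\emptyset$. Give each split $s$-cell with $s<r$ the weight
$$\min\big(1,\,8\sqrt{s/r}/\delta\big)^{1/2}.$$
Give non-root $r$-cells weight $1$, and all other cells weight $0$. Let $W_r$ be the total weight. For each split cell, the displayed weights sum over $r$ to at most $CL$. Together with (6), this gives
$$\sum_rW_r\le CnL.\tag{8}$$

Order $E_r'$ greedily: the next hyperedge $f$ maximizes the total weight $g_f$ of the cells that it meets and no earlier hyperedge meets. The gains $g_f$ are nonincreasing and sum to at most $W_r$. Define the rank $i(f)$ to be $\lfloor\log_\Gamma g_f\rfloor$ if $g_f\ge1$, and $0$ otherwise.

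The *owner* of a vertex $u\in\bigcup E_r'$ is the first hyperedge containing it. Let $i(u)$ be the rank of its owner. Order the vertices by their owners, breaking ties arbitrarily and putting unowned vertices last. The first vertex of a cell is its *leader*.

For an owned vertex $u$, let $s(u)\le r$ be the largest scale up to $r$ at which $u$ leads its cell. Call that cell $Q(u)$ and its weight $\omega(u)$. The cells $Q(u)$ are distinct, and $Q(u)$ is first met by the owner of $u$. Therefore
$$\sum_{u\text{ owned by }f}\omega(u)\le g_f.\tag{9}$$

If $s(u)<r$, then $Q(u)$ is split. Let $u^+$ be the leader of the $2s(u)$-cell containing it. Then $u^+$ precedes $u$, and
$$s(u^+)\ge2s(u),\qquad Q(u^+)\supseteq Q(u),\qquad\rho(u,u^+)\le8s(u).$$

For $e\in E_r'$, let $\operatorname{Ch}(e)$ be the union of the chains $u,u^+,u^{++},\dots$ over $u\in e$. For every $i\ge0$,
$$\sum_{z\in\operatorname{Ch}(e):\ i(z)\le i}\omega(z)\le\Gamma^{i+1}.\tag{10}$$
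To see this, assume the sum has at least one term, and let $f$ be the first hyperedge of rank at most $i$. The cells $Q(z)$ in the sum all meet $e$, and none is met before $f$. So $e$ was available when $f$ was chosen. The sum is therefore at most $g_f<\Gamma^{i+1}$.

From now on, regard the forest links of Step 2 as joining the leaders of their cells. For each $f\in E_r'$, choose an *anchor* $a_f\in f$, treated as a new node. Follow the forest from the $r$-cell of $a_f$ to the first cell of rank greater than $i(f)$, possibly the starting cell. Link $a_f$ to the leader of that cell.

This anchor link has rank $i(f)$. A forest link has the rank of its starting cell. Every link of rank $i$ has $\rho$-length at most $C(i+1)r$.

**Everything constructed in Steps 1–3 depends only on $H,p,\delta$, and is known to the decoder.**

### Step 4. The message

At scale $r$, call an owned vertex $u$ *marked* if either $s(u)=r$, or $s(u)<r$ and
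$$\|X(u)-X(u^+)\|_\infty>\delta\sqrt{r\,s(u)}.$$
By (5) and a union bound over $j$, the latter event has probability at most $(8\sqrt{s(u)/r}/\delta)^p$. Since $p\ge1$,
$$\Pr[u\text{ marked}]\le\omega(u)^2\quad\text{unless $u$ leads a root cell.}\tag{11}$$
Let $q(u)$ be the first marked vertex in $u,u^+,\dots$. Scales increase strictly along this chain, so
$$\|X(u)-X(q(u))\|_\infty\le\delta r\sum_{k\ge1}2^{-k/2}\le3\delta r.\tag{12}$$

The encoder gives each $j\in J$ an independent, uniformly random infinite binary *name*. Put
$$\theta_i=8^{-i}\delta r,\qquad b_i=\lceil C_0(i+L)\rceil,\qquad M_i=\big((i+1)8^i/\delta\big)^p,$$
where $C_0=C_0(p)$ is chosen in Step 6. Let $[y]_\theta$ denote coordinatewise rounding towards zero to a multiple of $\theta$.

The *label* of a rank-$i$ link $a\to a'$ is $[X(a)-X(a')]_{\theta_i}$. It is written as a list of its nonzero entries, each with the $b_i$-bit prefix of its name. By (4) and (5), its length has root mean square at most $Cb_iM_i$. The choice $\Gamma=16^p$ gives
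$$\sum_{i\ge0}\Gamma^{-i}b_iM_i\le C\delta^{-p}L.\tag{13}$$

The message has four parts, each covering all scales $r$ with $E_r'\ne\emptyset$.

**(i) Marks.** For a split $s$-cell $Q$ and a scale $r>s$, at most one vertex has $Q(u)=Q$. Record whether it is marked, recording $0$ if there is no such vertex. For each $Q$, send these bits for $r=2s,4s,\dots$ up to the last $1$, in self-delimiting form. The $k$th bit is $1$ with probability at most $8\cdot2^{-k/2}/\delta$. The expected total length is at most $CnL$.

**(ii) Forest labels.** Send the labels of all forest links. By (6), (7) and (13), the expected length is at most $Cn\delta^{-p}L$.

**(iii) Anchor labels and dictionaries.** Call $f$ *active* if it owns a marked vertex that does not lead a root cell. For each active $f$, send the label of its anchor link. Also send its *dictionary*, the list of $b_{i(f)}$-bit prefixes for the indices in
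$$A_f=\{j:\operatorname{osc}_f(X_j)\ge\theta_0\}.$$
By (3) and (4), these data have root mean square length at most $Cb_{i(f)}M_{i(f)}$. By (9) and (11),
$$\Pr[f\text{ active}]^{1/2}\le\min(1,g_f)\le g_f\Gamma^{-i(f)}.$$
Cauchy–Schwarz and (13) bound the expected cost of $f$ by $Cg_f\delta^{-p}L$. By (8), the total is at most $Cn\delta^{-p}L^2$.

**(iv) Offsets.** For each marked $z$ that does not lead a root cell, with owner $f$, send
$$\operatorname{off}(z)=[X(z)-X(a_f)]_{\theta_0}.$$
This vector is supported in $A_f$, so it is written as integers in dictionary order, without names. By (4), (11) and Cauchy–Schwarz, its expected cost is at most $C\omega(z)\delta^{-p}$. The total is at most $Cn\delta^{-p}L$.

The expected message length is therefore at most $Cn\delta^{-p}L^2$, as required.

### Step 5. Decoding with full names

First suppose the decoder can identify the index $j$ of every transmitted entry. Fix $e\in E_r'$, and let $o$ be the leader of the root of its piece. Every vertex of $\operatorname{Ch}(e)$ lies in an $r$-cell meeting $e$. These vertices and their owners therefore lie in the same piece.

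Let $z_0$ be the earliest vertex of $\operatorname{Ch}(e)$. Then $s(z_0)=r$, so $z_0$ is marked. Also $i(z_0)\ge i(z)$ for every $z\in\operatorname{Ch}(e)$.

The *route* of $z\in\operatorname{Ch}(e)\setminus\{o\}$ is the sequence of links from the anchor of its owner to $o$. Its ranks increase strictly, starting from $i(z)$. The route of $o$ is empty, and $\operatorname{off}(o)=0$.

Let $a_i(z)$ be the starting point of the first link of rank at least $i$ on the route, or $o$ if there is none. The links before this point comprise at most one anchor link, of rank less than $i$, and at most $i$ forest links. Hence $\rho(z,a_i(z))\le C(i+1)r$, and
$$\rho\big(a_i(z),a_i(z_0)\big)\le C(i+1)r.\tag{14}$$

Fix $z\in q(e)$ and put $T_i=X(a_i(z))-X(a_i(z_0))$. Let $\Delta_i$ be the rank-$i$ label on the route of $z$ minus the rank-$i$ label on the route of $z_0$, with absent labels taken as zero. Then $T_i=0$ for large $i$, and
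$$\|T_i-T_{i+1}-\Delta_i\|_\infty\le2\theta_i.$$

The decoder starts with $S_i=0$ above all ranks on the two routes and works down to $i=i(z)$. It obtains $S_i$ from $S_{i+1}+\Delta_i$ by deleting all entries of absolute value at most $4\theta_i$. We claim that
$$\|S_i-T_i\|_\infty\le8\theta_i,\qquad\operatorname{supp}S_i\subseteq\{j:|(T_i)_j|\ge\theta_i\}.\tag{15}$$
Inductively, the error before deletion is at most $8\theta_{i+1}+2\theta_i=3\theta_i$. After deletion it is at most $7\theta_i$, and every surviving index has $|(T_i)_j|>\theta_i$. This proves (15).

By (12) and (15), for every $u\in e$ with $q(u)=z$, the vector
$$S_{i(z)}+\operatorname{off}(z)-\operatorname{off}(z_0)$$
is within $13\theta_0$ of $X(u)-X(z_0)$ in $\ell_\infty$. Delete its entries of absolute value at most $14\theta_0$, and call the result $R_z$. Then $R_z$ is within $27\theta_0$ of $X(u)-X(z_0)$, and it is supported in
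$$I=\Big\{j:\max_{u\in e}|X_j(u)-X_j(z_0)|\ge\theta_0\Big\}.$$
The output
$$\widehat D_e=\max_{z,z'\in q(e)}\|R_z-R_{z'}\|_\infty$$
is therefore within $54\theta_0=54\delta r$ of $D_e$.

### Step 6. Prefixes suffice

The actual decoder performs the same computation, identifying indices by prefixes. It uses $b_i$ bits when forming $S_i$, $b_{i(z)}$ bits when adding the offsets, and $b_0$ bits when comparing the $R_z$. These bits are available because it works downwards in rank and $i(z_0)\ge i(z)$.

For $z\in\operatorname{Ch}(e)$ and $i\ge i(z)$, let $I_{z,i}$ be the union of the following sets, defined whether or not $z$ is marked:

- $\{j:|(T_{i+1})_j|\ge\theta_{i+1}\}$;
- the supports of the rank-$i$ labels on the routes of $z$ and $z_0$;
- the sets $A_f$ for the owners of $z$ and $z_0$.

By (15), the computation agrees with Step 5 provided that the $b_0$-bit prefixes are distinct on $I$, and the $b_i$-bit prefixes are distinct on $I_{z,i}$ for every marked $z\in\operatorname{Ch}(e)$ and every $i\ge i(z)$.

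By (3), (5) and (14), each set in the list has the form $A(a,\theta)$, where $a$ is deterministic, $\|a\|_p\le C(i+1)r$ and $\theta\ge\theta_{i+1}$. So (4) gives $\mathbb E|I_{z,i}|^4\le CM_i^4$. Likewise $\mathbb E|I|^4\le CM_0^4$.

The names are independent of $\xi$. A union bound, Cauchy–Schwarz, (10) and (11) bound the failure probability by
$$CM_0^2\,2^{-b_0}+C\sum_{i\ge0}M_i^2\,2^{-b_i}\sum_{\substack{z\in\operatorname{Ch}(e)\\ i(z)\le i}}\Pr[z\text{ marked}]^{1/2}\ \le\ C\sum_{i\ge0}(1+\Gamma^{i+1})M_i^2\,2^{-b_i}.$$
The term $1$ accounts for $z=o$. The constant here does not depend on $C_0$, so the right side is at most $\delta^2$ once $C_0$ is large enough in terms of $p$.

This proves Lemma 9, and with it Proposition 8 and Theorem 3. ∎

## 7. Proof of Theorem 4

Let $q$ be a large prime, $d=q^2$ and $M=q^3$. We use the standard polynomial construction of nearly orthogonal vectors. For each of the $M$ polynomials $a$ of degree at most two over $\mathbb F_q$, let $u_a\in\mathbb R^d$ be the indicator of its graph, divided by $\sqrt q$. These are unit vectors, and $|\langle u_a,u_b\rangle|^2\le4/d$ for $a\ne b$.

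Choose independent random sets $S_1,\dots,S_M$ of polynomials, including each polynomial independently with probability $\beta=100/d$. With probability tending to one, both of the following hold.

1. Every polynomial lies in at least $50M/d$ of the sets. This follows from a Chernoff bound, since $\beta M=100q$.
2. No $k=\lfloor d\ln d/800\rfloor$ of the sets cover all polynomials. Indeed, $(1-\beta)^k\ge d^{-1/4}$, so a given $k$ sets cover with probability at most $\exp(-d^{5/4})$. There are only $\exp(O(d\ln^2d))$ choices.

Fix such sets. On $\mathbb R^{d+1}$, define
$$N_i(x,t)=\max\Big(|t|,\ \max_{a\in S_i}|\langle u_a,x\rangle|\Big).$$
Let $c$ be a $\frac12$-sparsifier of $\sum_iN_i^2$. Evaluating at $(0,1)$ gives $\sum_ic_i\le3M/2$.

If $c$ has size at most $k$, some polynomial $a$ belongs to no retained set. At $(u_a,0)$, the reweighted sum is then at most $6M/d$, while the original sum is at least $50M/d$. This is a contradiction. ∎
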